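\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{question}{Question}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\area}{Area}
\newcommand{\Mg}{\mathcal M_g}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{The diameter and the center of the thick part of moduli space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the set of closed hyperbolic surfaces of genus $g$ with systole at least $\eps$ has diameter $(1+o(1))\log(g/\eps)$ as $g\to\infty$, both in the Teichm\"uller metric and in Thurston's Lipschitz metric. These diameters were previously known up to a constant factor. We also show that this set lies in the Teichm\"uller ball of half that radius about the curve $y^2=x^{2g+2}-1$.
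\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A graph or a multi-geodesic on a closed hyperbolic surface $X$ is \emph{filling} if its complement is a union of disks. Let $L(X)$ be the least length of a filling multi-geodesic. Gao-Wang-Wang \cite{GWW} found the minimum of $L$ on the moduli space $\Mg$, which is about $7.05g$. Gao-Wang-Wu \cite{GWWu} showed that for fixed $\eps$ the function $L$ has order $g$ on the whole \emph{thick part}
$$\Mg^\eps=\{X\in\Mg:\sys(X)\geqslant\eps\}.$$
So every thick surface is glued from a polygon of perimeter $O(g)$. To understand the shape of moduli space in large genus, one needs to know how far apart two gluing patterns can put the resulting surfaces. The standard measures are the Teichm\"uller metric and Thurston's asymmetric Lipschitz metric,
$$d_T(X,Y)=\tfrac12\inf_f\log K(f),\qquad d_L(X,Y)=\inf_f\log\Lip(f).$$
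Here $f:X\to Y$ runs over all orientation-preserving homeomorphisms and $K(f)$ is the quasiconformal dilatation. Rafi-Tao \cite{RT} proved that both diameters of $\Mg^\eps$ are comparable to $\log(g/\eps)$. The best maps between two thick surfaces therefore have polynomial distortion in $g$, and the exponent was left undetermined.

\begin{question}\label{ques}
What is the asymptotic value of the diameter of the thick part?
\end{question}

We answer Question \ref{ques} for both metrics. Throughout, $C$ and $c$ are positive absolute constants that may change from line to line, $g$ is larger than an absolute constant, and
$$\omega(g)=\sqrt{\log g\,\log\log g}.$$

\begin{thm}\label{thm:main}
For every $0<\eps\leqslant1$,
\begin{gather*}
\log\frac g\eps-C\ \leqslant\ \diam_T\Mg^\eps\ \leqslant\ \log\frac g\eps+C\omega(g),\\
\log\Big(\frac g\eps\log\frac2\eps\Big)-C\ \leqslant\ \diam_L\Mg^\eps\ \leqslant\ \log\Big(\frac g\eps\log\frac2\eps\Big)+C\omega(g).
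\end{gather*}
\end{thm}

Thus any two surfaces with systole at least $1$ are related by a $g^{2+o(1)}$-quasiconformal map and by a $g^{1+o(1)}$-Lipschitz map, and neither exponent can be lowered.

The upper bounds come from two estimates that hold on all of $\Mg$. Let $Z_g$ be the Riemann surface $y^2=x^{2g+2}-1$, which is tiled by four regular right-angled $(2g+2)$-gons. Put
$$n(X)=g+\sum_{\ell(\gamma)<1}\frac1{\ell(\gamma)},$$
where the sum is over simple closed geodesics of $X$.

\begin{thm}\label{thm:center}
Every $X\in\Mg$ satisfies $d_T(X,Z_g)\leqslant\frac12\log n(X)+C\omega(g)$.
\end{thm}

The second estimate shows that the shortest filling multi-geodesic controls the Lipschitz metric.

\begin{thm}\label{thm:lip}
All $X,Y\in\Mg$ satisfy
$$d_L(X,Y)\leqslant\log\frac{L(Y)}{\min(\sys(X),1)}+C\omega(g).$$
The same holds with $L(Y)$ replaced by the length of any filling graph on $Y$.
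\end{thm}

There are two ingredients in the proofs. We first cut a surface into about $M^2$ pieces, each having about $1/M^2$ of the genus, so that every edge of a given graph is cut only about $M$ times (Theorem \ref{thm:blocks}). We then match these pieces with pieces of the target surface and recurse. This gives an $\ell^\infty$ length inequality for the Lipschitz metric and an $\ell^2$ length inequality for the Teichm\"uller metric (Propositions \ref{prop:cross} and \ref{prop:flat}).

Theorems \ref{thm:main} and \ref{thm:center} say that $Z_g$ is asymptotically a center of the thick part.

\begin{cor}\label{cor:radius}
For $0<\eps\leqslant1$, the least radius of a Teichm\"uller ball in $\Mg$ containing $\Mg^\eps$ is $\frac12\log(g/\eps)+O(\omega(g))$. A ball about $Z_g$ attains this value.
\end{cor}

A typical surface is asymptotically as far from this center as a thick surface can be, and no other hyperelliptic surface is substantially closer to it.

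\begin{cor}\label{cor:random}
With Weil-Petersson probability tending to $1$ as $g\to\infty$, the Teichm\"uller distances from $X\in\Mg$ to $Z_g$ and to the hyperelliptic locus are both $\frac12\log g+O(\omega(g))$.
\end{cor}

Rafi-Tao obtained their upper bound by sorting pants graphs with simultaneous Whitehead moves. Each round of moves loses a constant factor, so that method does not give the exponent. Our lower bounds use their comparison of an expander with a surface that has a short dividing curve \cite{RT}. For the Teichm\"uller metric we apply it to many dividing curves at once.

Removing handles one at a time along linked chords, as in Lemma \ref{lemma:split}, is the classical cut-and-paste procedure, made quantitative by Lazarus-Pocchiola-Vegter-Verroust \cite{LPVV}. Proposition \ref{prop:cross} is an edgewise estimate of the kind sought in Negami's problem on joint crossing numbers \cite{Neg}. The bound of $O(g)$ crossings for each pair of edges \cite{Neg,HKMT,FHM} would give $2\log g$ in Theorem \ref{thm:main}. At the bottom of our recursion we use a theorem of Matou\v sek-Sedgwick-Tancer-Wagner \cite{MSTW}. For other results on the shape of $\Mg$ in large genus, see \cite{APP} for subsets defined by systoles and \cite{CP,Wu} for the Weil-Petersson diameter.

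We treat closed surfaces only, and distances are measured in $\Mg$ rather than along paths inside $\Mg^\eps$. We do not prove that the error term $C\omega(g)$ can be replaced by a constant.

In Section \ref{sec:blocks} we construct the pieces. Section \ref{sec:ineq} contains the two length inequalities. In Section \ref{sec:diam} we construct two distant surfaces and prove the results stated above.

\section{Blocks from arc systems}\label{sec:blocks}

Surfaces are oriented, homeomorphisms preserve orientation, and curves are in general position. We fix
$$\Lambda=\log 2g,\qquad M=\lceil e^{\omega(g)}\rceil.$$
A \emph{block} is a compact connected surface with exactly one boundary circle. An \emph{arc system} is a finite set of disjoint properly embedded arcs. Parallel and inessential arcs are allowed. For a subsurface $V$, we write $A_V$ for the arc system formed by the components of the intersection of $V$ with the arcs of $A$.

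\begin{thm}\label{thm:blocks}
Let $S$ be a block of genus $h$ with $M^2\leqslant h\leqslant g$. Let $A$ be an arc system on $S$ and let $W\geqslant\max(|A|,h)$. Then the interior of $S$ contains disjoint blocks $V_1,\dots,V_m$ of genera $h_1,\dots,h_m$ such that
\begin{gather}
m\leqslant CM^2\Lambda\quad\text{and}\quad h-\textstyle\sum_i h_i\leqslant CM^2\Lambda,\label{eq:few}\\
h_i\leqslant 3h/M^2\quad\text{and}\quad |A_{V_i}|\leqslant 12W/M\quad\text{for all }i,\label{eq:small}\\
\text{every arc of $A$ meets $V_1\cup\dots\cup V_m$ in at most $CM\Lambda$ subarcs.}\label{eq:mult}
\end{gather}
\end{thm}

\subsection{Frames and layers}

A \emph{frame} of a connected surface $\Sigma$ with nonempty boundary is an arc system that cuts $\Sigma$ into one disk. It has $1-\chi(\Sigma)$ arcs. Every arc system is disjoint from some frame: add arcs until all complementary regions are disks, discard arcs until one region is left, and push the remaining arcs slightly aside.

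The \emph{genus} of an embedded graph is the total genus of its regular neighborhood. Deleting an edge lowers the genus by at most one. If the neighborhood of a connected graph has several boundary circles, then some edge has different circles on its two sides. Deleting that edge preserves connectedness and genus. Hence
\begin{equation}\label{eq:oneface}
\text{every connected graph has a subgraph whose neighborhood is a block of the same genus.}
\end{equation}

Let $S$ be a block of genus $h$ with an arc system $A$ and a frame $E$ disjoint from $A$. We call the arcs of $E$ \emph{chords}. Two chords are \emph{linked} if their endpoints alternate along $\partial S$. Let $\beta$ be a circle parallel and close to $\partial S$. For $D\subset E$, let $\beta\cup D$ denote the graph formed by $\beta$ and the chords of $D$, shortened so that they end on $\beta$. The graph $\beta\cup E$ has genus $h$. If no two chords of $D$ are linked, then $\beta\cup D$ has genus zero.

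The \emph{layer} of $D$ is a thin regular neighborhood of $\partial S\cup D$ that contains $\beta\cup D$ in its interior. Removing the layer leaves a connected surface $S'$ with frame $E\setminus D$. We call $D$ \emph{admissible} if $\partial S'$ is connected. In that case the Euler characteristic shows that $\beta\cup D$ has genus $|D|/2$ and that $S'$ is a block of genus $h-|D|/2$. A linked pair is admissible. If $D$ is admissible in $S$ and $D'$ is admissible in $S'$, then $D\cup D'$ is admissible in $S$.

Each arc of $A$ meets $S'$ in one arc. It meets the layer in its two end segments, and each of these crosses $\beta$ once. We keep the name $A$ for the arc system induced on $S'$.

\subsection{Two simple cases}

The first lemma suffices when only a few blocks are wanted.

\begin{lemma}\label{lemma:split}
Let $A$ be an arc system on a block $S$ of genus $h\geqslant t_1+\dots+t_k$. Then the interior of $S$ contains disjoint blocks of genera $t_1,\dots,t_k$, each of which meets every arc of $A$ in at most two subarcs.
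\end{lemma}

\begin{proof}
Take a frame disjoint from $A$. A block of positive genus has a linked pair of chords, so we can remove $t_1$ linked pairs in succession. Their union $D$ is admissible and $\beta\cup D$ has genus $t_1$. Every arc of $A$ crosses this graph twice, so \eqref{eq:oneface} gives the first block inside the layer of $D$. Continue in $S'$.
\end{proof}

The second lemma suffices when the topology is small. It rests on \cite[Theorem 1.2]{MSTW}: for arc systems $E$ and $E'$ on a compact connected surface, there is a homeomorphism $\varphi$, fixing the boundary pointwise, such that $\varphi(E)$ and $E'$ cross at most $C(|E|+|E'|)^4$ times in total.

\begin{lemma}\label{lemma:base}
Let $A$ and $B$ be arc systems without common endpoints on a compact connected surface $\Sigma$ with nonempty boundary. There is a homeomorphism $\varphi$, fixing $\partial\Sigma$ pointwise, such that every arc of $\varphi(A)$ crosses every arc of $B$ at most $C(2-\chi(\Sigma))^4$ times.
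\end{lemma}

\begin{proof}
In a disk one crossing for each pair is enough, because both systems can be straightened to Euclidean chords. In general, take frames $E$ disjoint from $A$ and $E'$ disjoint from $B$, and put $k=2-\chi(\Sigma)$. By the theorem just quoted, we may assume that $E$ cuts $E'$ into at most $Ck^4$ subarcs. Apply the disk case in $\Sigma$ cut along $E$. Then every arc of $A$ crosses $E'$ at most $Ck^4$ times. Now apply the disk case in $\Sigma$ cut along $E'$.
\end{proof}

\subsection{General case}

The idea is to divide $\partial S$ into about $M$ intervals and to remove, in each round, only chords that run between matched intervals. The obstacle is that these chords may be nested and carry no genus. We therefore keep such chords, mark them, and let them take part in all later rounds.

\begin{proof}[Proof of Theorem \ref{thm:blocks}]
We remove layers from $S$ in rounds. Before each round we have a block, still called $S$, and a frame $E=N\sqcup U$ disjoint from $A$. The chords of $N$ are \emph{marked}, and no two of them are linked. Initially $N=\emptyset$.

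Put $u=|U|\leqslant2h$. Since $\beta\cup N$ has genus zero, the current block has genus at most $u$. We stop if $u<M^2$. Otherwise we perform the following four steps.

\smallskip
\emph{Step 1: regions.} Cut $\partial S$ into at most $2M$ intervals, each containing at most $3W/M$ endpoints of $A$ and at most $3u/M$ endpoints of $U$. The marked chords that join two given distinct intervals, if there are any, form a \emph{ladder}. Marked chords are unlinked, so the ladders are the edges of a simple outerplanar graph on the set of intervals. Hence there are at most $4M$ ladders.

Consider an interval $I$. A marked chord with an endpoint between two endpoints of a ladder from $I$ to $J$ must end in $I$ or in $J$. So the endpoints of one ladder are consecutive among all ladder endpoints in $I$. Cut $I$ again, immediately after the last endpoint of each ladder. A marked chord with both ends in $I$ encloses no ladder endpoint, so the new cuts do not separate its ends.

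After doing this for every $I$, we have at most $10M$ intervals, and each meets at most one ladder. A \emph{region} is either a pair of intervals joined by a ladder or a single interval that meets no ladder. Every marked chord has both ends in one region.

\smallskip
\emph{Step 2: bundles.} Put $b=\lceil u/M^2\rceil\leqslant3h/M^2$. For each unordered pair of regions, possibly equal, divide the chords of $U$ that join them into \emph{bundles} of $b$ chords and at most one smaller bundle. A region contains at most $6u/M$ endpoints of $U$, so it meets at most $6M+10M=16M$ bundles. We can therefore color the bundles greedily with $32M$ colors so that bundles of the same color meet no common region. The bundles of some color have a union $Q$ with $|Q|\geqslant u/(32M)$.

\smallskip
\emph{Step 3: the layer.} Let $D$ be a maximal admissible subset of $N\cup Q$ and remove its layer. In the new block put
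$$N'=(N\cup Q)\setminus D,\qquad U'=U\setminus Q.$$
No two chords of $N'$ are linked in the new block, since otherwise they could be added to $D$. So the next round can begin.

\smallskip
\emph{Step 4: blocks in the layer.} The graph $\beta\cup D$ has genus $|D|/2$. Open $\beta$ at the cut points of Step 1. The resulting graph has at most $10M$ components and genus at least $|D|/2-10M$.

By the choice of regions and of $Q$, each component involves at most two regions and the chords of at most one bundle. Without those chords it is a subgraph of $\beta\cup N$, so its genus is at most $b$. It involves at most four intervals, so at most $12W/M$ end segments of $A$ cross it. By \eqref{eq:oneface}, each component yields a block of the same genus inside the layer. These blocks are disjoint and satisfy \eqref{eq:small}. Together they meet each arc of $A$ in at most two subarcs.

\smallskip
Each round multiplies $u$ by at most $1-1/(32M)$, so there are $T\leqslant CM\Lambda$ rounds. This gives \eqref{eq:mult}. There are at most $10MT$ blocks, and the genus they miss is at most $10MT+M^2$. This gives \eqref{eq:few}.
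\end{proof}

\section{Two length inequalities}\label{sec:ineq}

Both inequalities are proved by recursion on the genus. If $F(h)\leqslant(M\Lambda)^C$ for $h<1$ and
\begin{equation}\label{eq:rec}
F(h)\leqslant C\Lambda^2F(h/M)+(M\Lambda)^C\qquad(1\leqslant h\leqslant g),
\end{equation}
then $F(g)\leqslant e^{C\omega(g)}$. Indeed, at most $1+\log g/\log M$ iterations are needed, and both $\log(M\Lambda)$ and $\log\Lambda\cdot\log g/\log M$ are $O(\omega(g))$.

We also use the following consequence of the classification of surfaces. Suppose that $(V_i)$ and $(V_i')$ are two families of disjoint blocks in the interior of a block $S$, and that $V_i$ and $V_i'$ have the same genus for every $i$. Then a homeomorphism fixing $\partial S$ pointwise takes each $V_i$ to $V_i'$.

\subsection{Crossings with an arc system}

\begin{prop}\label{prop:cross}
Let $A$ and $B$ be arc systems without common endpoints on a block $S$ of genus $h\leqslant g$, and let $W\geqslant\max(|B|,h)$. There is a homeomorphism $\varphi$, fixing $\partial S$ pointwise, such that every arc of $\varphi(A)$ crosses $B$ at most $e^{C\omega(g)}W$ times in total.
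\end{prop}

\begin{proof}
Let $F(h)$ be the least number that can replace $e^{C\omega(g)}$ for all blocks of genus at most $h$. We prove \eqref{eq:rec}. Fix an integer $m$ with $M^2\leqslant m\leqslant CM^2\Lambda$ that bounds both quantities in \eqref{eq:few}. For genus at most $2m$, Lemma \ref{lemma:base} gives the constant $Cm^4$. So let $S$ have genus $h>2m$.

Theorem \ref{thm:blocks} gives blocks $V_i$ for $A$ and blocks $V_j'$ for $B$. Pad the two lists of genera with zeros so that each has $m$ entries. Then decrease some entries so that each list has sum $h-m$. The entries are at most $h_*=3h/M^2$. Their mean $\bar h$ is at least $h/(2m)$, so $h_*/\bar h\leqslant C\Lambda$.

Order the first list so that its partial sums satisfy $|s_i-i\bar h|\leqslant h_*$. This can be done greedily: if $s_i\geqslant i\bar h$, take next an unused entry that is at most $\bar h$, and otherwise take one that is at least $\bar h$. Order the second list in the same way, with partial sums $s_j'$. Let $t_{ij}$ be the length of $[s_{i-1},s_i]\cap[s'_{j-1},s'_j]$. At most $2m$ of these integers are nonzero, and $t_{ij}\neq0$ implies
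$$|i-j|\leqslant1+2h_*/\bar h\leqslant C\Lambda.$$

For the pairs with $t_{ij}\neq0$, Lemma \ref{lemma:split} gives disjoint blocks $V_{ij}\subset V_i$ and disjoint blocks $V'_{ij}\subset V'_j$, both of genus $t_{ij}\leqslant h/M$. Every arc of $A$ has at most $CM\Lambda^2$ subarcs in $\bigcup V_{ij}$, and every arc of $B$ has at most $CM\Lambda^2$ subarcs in $\bigcup V'_{ij}$. Each $V'_{ij}$ contains at most $24W/M$ subarcs of $B$, and $24W/M\geqslant t_{ij}$.

After moving $A$ by a homeomorphism, we may assume that $V_{ij}=V'_{ij}$ for all these pairs. The complement $\Sigma$ of the blocks is connected, has genus $m$, and has at most $2m+1$ boundary circles. Apply the definition of $F(h/M)$ in each block and Lemma \ref{lemma:base} in $\Sigma$. The resulting homeomorphisms fix the boundaries, so they fit together. An arc of $A$ now crosses $B$ at most
$$CM\Lambda^2\cdot F(h/M)\,\frac{24W}{M}\;+\;CM\Lambda^2\cdot CM\Lambda^2W\cdot Cm^4$$
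times. This proves \eqref{eq:rec}.
\end{proof}

\subsection{Flat lengths on $Z_g$}

The substitution $x=e^{2\pi iz/(2g+2)}$ identifies $\mathbb C\setminus\{0\}$ with the flat cylinder $\mathbb C/(2g+2)\mathbb Z$. The branch points of the double cover $Z_g\to\widehat{\mathbb C}$ become the integers.

An \emph{odd interval} is a set $I\subset\{0,\dots,2g\}$ of $2h+1$ consecutive integers. Let $\Delta_I$ be the closed disk with diameter $[\min I-\frac14,\max I+\frac14]$. Its preimage $Z_I\subset Z_g$ is a block of genus $h$. Disjoint odd intervals give disjoint disks. For $I=\{0,\dots,2g\}$, the complement of $Z_I$ in $Z_g$ is a disk.

Let $\delta(z)$ be the distance from $z$ to the integers, let $O_z$ be the open disk of radius $\delta(z)/2$ about $z$, and put $\Omega_I=\bigcup_{z\in\Delta_I}O_z$. We claim that
\begin{equation}\label{eq:overlap}
\text{for pairwise disjoint odd intervals $I_i$, no point lies in more than $16$ of the sets $\Omega_{I_i}$.}
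\end{equation}
Suppose that $w\in O_z$ with $z\in\Delta_{I_i}$. Then $|w-z|<\delta(w)$. The center of $\Delta_{I_i}$ is an integer, so its radius is at least $\delta(z)>\frac23\delta(w)$. Hence $\Delta_{I_i}$ contains a disk of radius $\delta(w)/2$ that lies within distance $2\delta(w)$ of $w$. Comparing areas gives \eqref{eq:overlap}.

Let $q$ be a holomorphic quadratic differential on $Z_g$, and let $\mu$ be the push-forward of the measure $|q|$ to the sphere. For a path $\alpha$ in $Z_g$, let $\ell_q[\alpha]$ be the infimum of the $|q|^{1/2}$-lengths of the paths homotopic to $\alpha$ with fixed endpoints.

For $z\in\Delta_I$, the disk $O_z$ is embedded and evenly covered. On each sheet we have $q=\psi\,dz^2$ with $\psi$ holomorphic, so the mean value inequality gives $|\psi(z)|\leqslant4\mu(O_z)/\delta(z)^2$. Therefore
\begin{equation}\label{eq:mean}
\ell_q[\alpha]\leqslant2\,\mu(\Omega_I)^{1/2}\int_\alpha\frac{|dz|}{\delta(z)}\qquad\text{for every path $\alpha$ in $Z_I$ that avoids the branch points.}
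\end{equation}

\begin{prop}\label{prop:flat}
Let $A$ be an arc system on a block $Z_I$ of genus $h$, and let $W\geqslant\max(|A|,h)$. There is a homeomorphism $\varphi$ of $Z_I$, fixing the boundary pointwise, such that for every $q$,
$$\sum_{a\in A}\ell_q[\varphi(a)]^2\leqslant e^{C\omega(g)}\,W\mu(\Omega_I).$$
\end{prop}

\begin{proof}
Let $F(h)$ be the least number that can replace $e^{C\omega(g)}$ for genus at most $h$. We again prove \eqref{eq:rec}.

If $h<M^2$, we use no blocks in what follows. Otherwise apply Theorem \ref{thm:blocks} and discard the blocks of genus zero. Use Lemma \ref{lemma:split} to replace each remaining block, of genus $h_i$, by a sub-block $V_i$ of genus $h_i-1$. Then \eqref{eq:few} and \eqref{eq:mult} still hold, and $|A_{V_i}|\leqslant24W/M$.

If any block remains, then $\sum(2h_i-1)\leqslant2h-1$. So there are disjoint odd intervals $I_i\subset I$ with $|I_i|=2h_i-1$ that avoid the two ends of $I$. After moving $A$ by a homeomorphism, we may assume that $V_i=Z_{I_i}$. Let $\Sigma$ be the complement of these blocks in $Z_I$.

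The intervals $I_i$ and the remaining single integers partition $I$ into $k\leqslant CM^2\Lambda$ parts, and $2-\chi(\Sigma)\leqslant Ck$. In $\Delta_I$, draw the vertical chord through each half-integer that separates two parts. Also draw a vertical segment from the top of each $\Delta_{I_i}$ up to $\partial\Delta_I$. These arcs cut $\Delta_I\setminus\bigcup\Delta_{I_i}$ into disks, each containing at most one branch point. Their lifts therefore form a system $B$ of at most $4k$ arcs that cuts $\Sigma$ into disks.

On $\partial\Sigma\cup B$ we have $\delta(z)\geqslant\max(|\operatorname{Im}z|,\frac14)$. So each of its circles and arcs has $|dz|/\delta$-length at most $C\Lambda$, and the total length is at most $Ck\Lambda$.

By Lemma \ref{lemma:base}, a homeomorphism of $\Sigma$ fixing the boundary arranges that every subarc $\alpha\in A_\Sigma$ crosses $B$ at most $Ck^5$ times. Push each piece of $\alpha$ to the boundary of the complementary disk containing it. Then \eqref{eq:mean} gives
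$$\ell_q[\alpha]\leqslant Ck^6\Lambda\,\mu(\Omega_I)^{1/2}.$$
In each $Z_{I_i}$, apply the definition of $F(h/M)$ with $24W/M$ in place of $W$. None of these homeomorphisms depends on $q$. Let $\varphi$ be the resulting homeomorphism of $Z_I$.

Every arc of $A$ is a concatenation of at most $CM\Lambda$ subarcs. By the Cauchy-Schwarz inequality,
$$\sum_{a\in A}\ell_q[\varphi(a)]^2\leqslant CM\Lambda\Big(F(h/M)\,\frac{24W}M\sum_i\mu(\Omega_{I_i})+CM\Lambda W\,k^{12}\Lambda^2\mu(\Omega_I)\Big),$$
where the first term is absent if there are no blocks. Since $\Omega_{I_i}\subset\Omega_I$, \eqref{eq:overlap} gives $\sum_i\mu(\Omega_{I_i})\leqslant16\mu(\Omega_I)$. This proves \eqref{eq:rec}.
\end{proof}

\section{The diameter of the thick part}\label{sec:diam}

We use the following form of the collar theorem \cite[Chapter 4]{Bus}. A simple closed geodesic of length $\ell$ has an embedded collar $\{|t|\leqslant w\}$, where $\sinh w=1/\sinh(\ell/2)$, with metric $dt^2+\ell^2\cosh^2t\,d\theta^2$ for $\theta\in\mathbb R/\mathbb Z$. Disjoint geodesics have disjoint collars.

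The geodesics of length at most $2\operatorname{arcsinh}1$ are simple and disjoint, so there are at most $3g-3$ of them. Outside their collars the injectivity radius is at least $\operatorname{arcsinh}1$. Inside such a collar it is at least $c\,\ell\cosh t$.

\subsection{A filling graph}

The next lemma is a standard discretization at the scale of the injectivity radius.

\begin{lemma}\label{lemma:graph}
Let $X\in\Mg$ and $\eps=\min(\sys(X),1)$. There is a filling graph $G\subset X$, with at most $Cn(X)$ edges and of length at most $Cg\log(2/\eps)$, that has the following property. For any weights $s_e\geqslant0$ on its edges, there is a Borel function $\rho\geqslant0$ with
$$\int_X\rho^2\leqslant C\sum_es_e^2\qquad\text{and}\qquad\rho\leqslant\frac C\eps\max_es_e,$$
such that every essential closed curve $\gamma$ is homotopic to a closed edge path of total weight at most $\int_\gamma\rho$.
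\end{lemma}

\begin{proof}
The function $r(x)=\min(\inj(x),1)$ is $1$-Lipschitz and at least $\eps/2$. Choose a maximal set of points $x_i$ such that the balls $B(x_i,r_i/100)$ are disjoint, where $r_i=r(x_i)$. Every point $x$ is then within $r(x)/49$ of some $x_i$. So the Voronoi cell $P_i$ of $x_i$ is an embedded convex polygon within distance $r_i/48$ of $x_i$. An area comparison shows that the balls $B(x_i,r_i/2)$ have bounded overlap and that each $P_i$ has a bounded number of sides.

Let $G$ be the union of the boundaries of the cells. It has at most $C\int_Xr^{-2}$ edges and length at most $C\int_Xr^{-1}$. The collar of a short geodesic of length $\ell$ contributes at most $C/\ell$ to the first integral and at most $Cw$ to the second. The rest of $X$ contributes at most $Cg$ to each. This gives the two bounds on $G$.

Let $\sigma_i$ be the total weight of the sides of $P_i$, and put
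$$\rho=C_1\sum_i\frac{\sigma_i}{r_i}\mathbf 1_{B(x_i,r_i/2)}$$
for a large absolute constant $C_1$. The two bounds on $\rho$ follow from the bounded overlap.

Cut $\gamma$ into consecutive pieces $\gamma_1,\dots,\gamma_k$ with initial points $p_j$. We choose them so that $\gamma_j$ has length $r(p_j)/20$ for $j<k$, and at most that length for $j=k$. Since $\gamma$ is essential, $k\geqslant2$. Join each $p_j$ to a vertex $v_j$ inside a cell that contains $p_j$.

Let $J_j$ index the cells that meet the closed ball of radius $r(p_j)/20$ about $p_j$. These cells lie in the embedded disk $B_j=B(p_j,r(p_j)/5)$, and the union of their boundaries is connected. So the path from $v_j$ to $v_{j+1}$ along $\gamma_j$ is homotopic to an edge path of weight at most $\sum_{i\in J_j}\sigma_i$.

For $i\in J_j$ we have $0.9\leqslant r_i/r(p_j)\leqslant1.1$ and $B_j\subset B(x_i,r_i/2)$. Hence, for large $C_1$, this weight is at most $\frac12\int_{\gamma_j}\rho$ when $j<k$. For $j=k$ it is at most $\frac12\int_{\gamma_1}\rho$, because $\gamma_1\subset B_k$ and $r(p_1)\geqslant0.9\,r(p_k)$. Summing over $j$ completes the proof.
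\end{proof}

Choose a spanning tree of $G$ and remove a disk neighborhood of it from $X$. What remains is a block $S_X$ of genus $g$, on which the other edges form an arc system $A_X$. A closed edge path is homotopic to a curve made of the corresponding arcs of $A_X$, joined by paths in $\partial S_X$.

\subsection{Two distant surfaces}

\begin{lemma}\label{lemma:far}
For $0<\eps\leqslant1$ there are $X,Y\in\Mg^\eps$ with
$$d_T(X,Y)\geqslant\log\frac g\eps-C\qquad\text{and}\qquad d_L(X,Y)\geqslant\log\Big(\frac g\eps\log\frac2\eps\Big)-C.$$
\end{lemma}

\begin{proof}
Glue both surfaces from pairs of pants whose cuffs all have length $\eps$. Every collar then has width $2w$ with $w\geqslant\log(2/\eps)$, and conformal modulus
$$H=2\arctan(\sinh w)/\eps\geqslant1/\eps.$$
A simple closed geodesic that is not a cuff crosses a collar and has length at least $2w>1$. So both systoles equal $\eps$.

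For $X$, attach $g$ one-holed tori to a chain of $g-2$ pairs of pants. Call a simple closed curve \emph{dividing} if it separates the surface into two parts, each of genus at least $g/3$. At least $g/4$ cuffs of $X$ are dividing.

For $Y$, glue the pants along a cubic expander graph on $2g-2$ vertices \cite{Bol}. This means that every set $P$ of at most $g-1$ vertices is left by at least $c_0|P|$ edges, where $c_0>0$ is absolute.

Let a dividing geodesic of $Y$ cross $k$ distinct cuffs. It enters the interiors of at most $2k$ pairs of pants. By comparing areas, each side contains at least $2g/3-1-2k$ entire pairs of pants. At most $6k+1$ edges leave either of these two sets of pants. Hence $6k+1\geqslant c_0(2g/3-1-2k)$, and so $k\geqslant cg$. It follows that every dividing curve on $Y$ passes completely through at least $cg$ collars.

In particular, every dividing curve on $Y$ has length at least $cg\log(2/\eps)$. Any homeomorphism $X\to Y$ takes a cuff of length $\eps$ to such a curve. This proves the bound for $d_L$.

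Now let $f:X\to Y$ be $K$-quasiconformal. Give $Y$ the conformal metric that is flat of circumference $1$ on each collar and vanishes elsewhere. Its area is $(3g-3)H$, and every dividing curve has length at least $cgH$ in it. The images of the collars of the dividing cuffs of $X$ are at least $g/4$ disjoint annuli, each of modulus at least $H/K$. By the length-area inequality, each has area at least $(cgH)^2H/K$. Therefore
$$(3g-3)H\geqslant\frac g4\,(cgH)^2\,\frac HK.$$
Hence $K\geqslant cg^2H^2\geqslant cg^2/\eps^2$, which proves the bound for $d_T$.
\end{proof}

\subsection{Proofs of the main results}

For a homeomorphism $f:X\to Y$, the formulas of Kerckhoff \cite{Ker} and Thurston \cite{Thu} give
\begin{equation}\label{eq:KT}
d_T(X,Y)\leqslant\frac12\log\sup_\gamma\frac{\Ext_Y(f\gamma)}{\Ext_X(\gamma)},\qquad d_L(X,Y)\leqslant\log\sup_\gamma\frac{\ell_Y(f\gamma)}{\ell_X(\gamma)},
\end{equation}
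where $\gamma$ runs over the classes of essential simple closed curves. The extremal length $\Ext(\gamma)$ is the supremum of $\ell_\rho(\gamma)^2/\area(\rho)$ over conformal metrics $\rho$, where $\ell_\rho(\gamma)$ is the infimum of lengths in the class. By the theorem of Jenkins and Strebel \cite{Str}, the supremum is attained by $|q|^{1/2}$ for some holomorphic quadratic differential $q$.

\begin{proof}[Proof of Theorem \ref{thm:center}]
Let $I=\{0,\dots,2g\}$ and choose a homeomorphism $f:X\to Z_g$ with $f(S_X)=Z_I$. Apply Proposition \ref{prop:flat} to $f(A_X)$ with $W=Cn(X)$, and replace $f$ by $\varphi\circ f$, where $\varphi$ is extended by the identity.

Fix a class $\gamma$. Let $q$ realize $\Ext_{Z_g}(f\gamma)$, normalized to have area $1$. Let $\lambda$ be the $|q|^{1/2}$-length of $\partial Z_I$. The estimate that gave \eqref{eq:mean} shows that $\lambda\leqslant C\Lambda$.

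Give weight $0$ to the edges of the spanning tree of $G$. Give weight $s_e=\ell_q[f(a)]+\lambda$ to the edge $e$ that corresponds to an arc $a\in A_X$. Then
$$\sum_es_e^2\leqslant e^{C\omega(g)}n(X).$$
The image of a closed edge path is homotopic to a curve made of the arcs $f(a)$ and of paths in $\partial Z_I$. So a closed edge path in the class $\gamma$ has weight at least $\ell_q(f\gamma)$.

By Lemma \ref{lemma:graph}, there is a conformal metric on $X$ of area at most $e^{C\omega(g)}n(X)$ in which every curve of the class $\gamma$ has length at least $\ell_q(f\gamma)$. Since $\ell_q(f\gamma)^2=\Ext_{Z_g}(f\gamma)$, we obtain
$$\Ext_{Z_g}(f\gamma)\leqslant e^{C\omega(g)}n(X)\Ext_X(\gamma).$$
The map $f$ does not depend on $\gamma$, so the theorem follows from \eqref{eq:KT}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lip}]
Let $\Gamma\subset Y$ be a filling graph of length $L$. For large $t$, subdivide it into at most $W=2tL$ edges, each of length at most $1/t$, with $W\geqslant g$. Remove from $Y$ a disk neighborhood of a spanning tree of the dual graph. The other dual edges form an arc system $B$ on the remaining block $S_Y$, and $|B|\leqslant W$. A closed curve in $S_Y$ that crosses $B$ exactly $\nu$ times is homotopic to a path of $\nu$ edges in $\Gamma$. So its geodesic has length at most $\nu/t$.

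By Proposition \ref{prop:cross}, there is a homeomorphism $f:X\to Y$ with $f(S_X)=S_Y$ such that every arc of $f(A_X)$ crosses $B$ at most $e^{C\omega(g)}W$ times.

Put $\eps=\min(\sys(X),1)$. Apply Lemma \ref{lemma:graph} with all weights equal to $1$. It shows that a closed geodesic $\gamma$ on $X$ is homotopic to a path of $k\leqslant C\ell_X(\gamma)/\eps$ edges of $G$. So $f\gamma$ is homotopic to a curve made of at most $k$ arcs of $f(A_X)$ and at most $k$ paths along $\partial S_Y$. Each of these paths can be chosen to cross $B$ at most $2W$ times. Therefore
$$\ell_Y(f\gamma)\leqslant k\,(e^{C\omega(g)}+2)\,\frac Wt\leqslant e^{C\omega(g)}\,\frac L\eps\,\ell_X(\gamma),$$
and \eqref{eq:KT} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:radius}]
Every $X\in\Mg^\eps$ has $n(X)\leqslant4g/\eps$. By Theorem \ref{thm:center}, $\Mg^\eps$ lies in the ball of radius $\frac12\log(g/\eps)+C\omega(g)$ about $Z_g$. The triangle inequality gives the upper bound for $\diam_T$.

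Every $Y\in\Mg^\eps$ has a filling graph of length at most $Cg\log(2/\eps)$ by Lemma \ref{lemma:graph}. So Theorem \ref{thm:lip} gives the upper bound for $\diam_L$.

Lemma \ref{lemma:far} gives both lower bounds. Finally, any ball containing $\Mg^\eps$ has radius at least half of $\diam_T\Mg^\eps$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:random}]
By Mirzakhani \cite[Section 4]{Mir}, with probability tending to $1$ we have $\sys(X)\geqslant1/\log g$, and the first eigenvalue of the Laplacian satisfies $\lambda_1(X)\geqslant c$. The first fact and Theorem \ref{thm:center} give $d_T(X,Z_g)\leqslant\frac12\log g+C\omega(g)$. Since $Z_g$ is hyperelliptic, it remains to bound the distance to the hyperelliptic locus from below.

We use the argument of Hersch \cite{Her} and Yang-Yau \cite{YY}. Let $f:X\to Y$ be $K$-quasiconformal and let $p:Y\to S^2\subset\mathbb R^3$ be holomorphic of degree two. By Hersch's lemma, after composing $p$ with a M\"obius transformation, the three coordinates of $p\circ f$ have mean zero on $X$. The Dirichlet energy of $p$ is $16\pi$, so that of $p\circ f$ is at most $16\pi K$. The squares of the three coordinates add up to $1$, and hence
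$$\lambda_1(X)\cdot4\pi(g-1)\leqslant16\pi K.$$
Thus $K\geqslant cg$, and $d_T(X,Y)\geqslant\frac12\log g-C$ for every hyperelliptic $Y$.
\end{proof}

\end{document}
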